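\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}

\title{Uniform boundedness of semistable abelian varieties\\ with a given conductor over $\C(t)$}
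\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the semistable abelian varieties over $\C(t)$ with no constant part, of dimension $g$ and of any given conductor, form at most $N(g)$ isogeny classes. The bound does not depend on the number of singular fibers.

The proof uses jet differentials, equidistribution and Bogomolov's theorem on logarithmic one-forms. We also show that the minimal slope of the Hodge bundle of a simple semistable abelian variety grows linearly with the number of singular fibers.
\end{abstract}

\tableofcontents

\section{Introduction}

Each finiteness theorem for abelian varieties raises the question of what the bound depends on. For rational torsion over number fields, the expected answer is the dimension and the degree of the field. Cadoret and Tamagawa \cite{CT12,CT13} bounded the $\ell$-primary torsion in the fibers of an abelian scheme over a curve. Ji, Song and Xie \cite{JSX26} recovered this from the growth of the genus of small multisections. These bounds depend on the abelian scheme. For abelian varieties with no constant part over the function field of a complex curve, Looper and Yap \cite{LY26} then bounded all torsion in terms of the dimension and the gonality; see also Gao and Gu \cite{GG26}. In particular, the number of singular fibers plays no role for torsion.

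Here we prove that it also plays no role in Shafarevich's problem of counting the abelian varieties themselves. Faltings \cite{Fal83} showed that the principally polarized abelian schemes of dimension $g$ over $\PP^1\setminus S$ form finitely many deformation families. Deligne's finiteness theorem \cite{Del87} bounds the number of their monodromy representations in terms of $g$ and $\#S$. For families of curves, Caporaso \cite{Cap02} gave a bound of the same kind, which Heier \cite{Hei04} made effective. All these bounds grow with $\#S$. An example of de Jong shows that growth occurs even if every point of $S$ is required to carry a singular fiber. Its fibers are not semistable, and Caporaso asked whether this is necessary \cite[\S2]{Cap00}. We settle the corresponding question for abelian varieties.

\subsection{Main Results}

Let $K=\C(t)$, and let $A$ be an abelian variety over $K$ with semistable reduction at every point of $\PP^1$. Its \emph{conductor} is the divisor $\sum_b r_b[b]$, where $r_b$ is the toric rank at $b$. We write $S(A)$ for the support of this divisor. We say that $A$ has \emph{no constant part} if its $K/\C$-trace is zero.

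\begin{theorem}\label{thm:cond}
For every $g\geq1$ there is an integer $N(g)$ with the following property. For any divisor $\mathfrak f$ on $\PP^1$, the semistable abelian varieties over $K$ of dimension $g$, with no constant part and with conductor $\mathfrak f$, form at most $N(g)$ isogeny classes.
\end{theorem}

\begin{example}
Semistability is necessary. Let $S$ have odd cardinality, and let $u$ be a M\"obius map sending three points of $S$ to $0,1,\infty$. Twist $y^2=x(x-1)(x-u)$ by the double cover branched over $S\setminus u^{-1}(\infty)$. The result has conductor $2\sum_{b\in S}[b]$, and different triples give non-isogenous curves.

Nor can we count all conductors supported in a given set. The $r$ curves $y^2=x(x-1)(x-\zeta t^2)$ with $\zeta^r=1$ are semistable and pairwise non-isogenous, and they have good reduction outside $\mu_{2r}\cup\{0,\infty\}$.
\end{example}

The Hodge bundle $\omega_A$ is a direct sum of line bundles on $\PP^1$. Let $\mu_{\min}(A)$ be the least of their degrees. Theorem~\ref{thm:cond} follows from the next two results.

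\begin{theorem}\label{thm:main}
For every $g\geq1$ and $\eps>0$ there is an integer $N(g,\eps)$ with the following property. For any nonempty finite set $S\subset\PP^1$, there are at most $N(g,\eps)$ isomorphism classes of principally polarized semistable abelian varieties $A/K$ of dimension $g$ such that
\[
S(A)\subset S,\qquad \mu_{\min}(A)\geq\eps\,\#S .
\]
\end{theorem}

\begin{theorem}\label{thm:ample}
For every $g\geq 1$ there is $c(g)>0$ such that every non-constant simple semistable abelian variety $A/K$ of dimension $g$ satisfies $\mu_{\min}(A)\geq c(g)\,\#S(A)$.
\end{theorem}

For simple abelian varieties we may also count isomorphism classes, and let the singular set be any fixed proportion of $S$ (Corollary~\ref{cor:simple}). The constants $N(g)$ and $N(g,\eps)$ are not effective. The proof uses the derivation of $K$ throughout, and gives nothing over number fields.

\subsection{Ideas of proofs}

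Most of the work is in Theorem~\ref{thm:main}. If it fails, an ultraproduct gives a generic solution, which generates a differential field $\FF$ over a field $\KK$ of rational functions of height $O(\#S)$.

\medskip\noindent\textbf{Step 1.} We show that $\FF$ has finite transcendence degree over $\KK$. We use the jet differentials of Green and Griffiths \cite{GG80}, with the probabilistic estimate of Demailly \cite{Dem11}; see \cite{Cad26} for an algebraic treatment. Their poles on $S$ can be removed by a negligible number of conditions. This step was suggested by the hidden derivative method for Reed--Solomon codes of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ26}.

\medskip\noindent\textbf{Step 2.} The solutions are now points of a finite-dimensional variety $W$. We find coordinates on $W$ whose values are polynomials in $t$. Differentiation does not raise the degree of a polynomial, but hyperbolicity forces it to raise the degree on $W$. So $W$ has arbitrarily large linear systems of bounded height.

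\medskip\noindent\textbf{Step 3.} These systems satisfy a form of the equidistribution inequality of Yuan \cite{Yua08}. We deduce an absolute Siegel lemma over $W$, in the spirit of \cite{Zha95,RT96}. It gives a one-form which annihilates the solutions and has positive degree on them.

\medskip\noindent\textbf{Step 4.} We pass a surface of comparatively small degree through many solutions. The one-form then spans a big line subsheaf of a logarithmic cotangent bundle, against Bogomolov's theorem. Logarithmic poles along the curves to be bounded are used in a similar spirit by Lu and Miyaoka \cite{LM95}.

\medskip
Theorem~\ref{thm:ample} is proved by Bost's slope method \cite{Bos96}. The gain comes from the identity components of the singular fibers, as in \cite{HS88,LY26}.

\subsection{Notations and Terminology}

Varieties are integral. We often write tensor products of line bundles additively. Degrees and intersection numbers over a finite cover of $\PP^1$ are divided by the degree of the cover. The derivation $d/dt$ and its extensions are denoted by $\delta$. The letter $C$ without index denotes a constant that may change from line to line.

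\section{Preliminaries}

\subsection{The moduli space of abelian varieties}

Fix $g$. Let $\cX$ be a smooth toroidal compactification of the complex moduli stack of principally polarized abelian varieties, with projective coarse space $X$ \cite[Chapters IV--VI]{FC90}. It is a proper Deligne--Mumford stack of dimension $n=g(g+1)/2$, and its boundary $D$ has normal crossings. The Hodge bundle $E$ is nef. It is a subbundle of a bundle $\mathcal H$ with a logarithmic connection $\nabla$, and
\[
\mathcal H/E\simeq E^\vee,\qquad \Omega:=\Omega^1_{\cX}(\log D)\simeq\Sym^2E .
\]
The line bundle $\lambda=\det E$ is semiample, and a power of it embeds the interior of $X$. Put $\kappa=\det\Omega$. Fix a very ample line bundle $\cL$ on $X$ such that $\cL-D$ is ample.

An abelian variety $A$ as in Theorem~\ref{thm:main} defines a morphism $\vp:\PP^1\to\cX$ with $\vp^*E=\omega_A$ and $\vp^{-1}(D)\subset S$. We call such a morphism \emph{admissible for $S$}. The Arakelov inequality \cite{Del87} gives $\deg\omega_A\leq g\,\#S/2$. Hence
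\begin{equation}\label{eq:adm}
\deg\vp^*\cL\leq C\,\#S,\qquad\text{every quotient of $\vp^*\Omega$ has slope at least }2\eps\,\#S .
\end{equation}
The second property persists on finite covers.

All geometric homomorphisms between semistable abelian varieties over $K$ are defined over $K$. Indeed, inertia acts on them both unipotently and through a finite group, and $\PP^1$ is simply connected. So non-isomorphic objects in Theorem~\ref{thm:main} give distinct points of $X(K)$.

We use the following standard estimates. Consider a smooth proper connected Deligne--Mumford stack of dimension $d$ with projective coarse space. Fix a finitely generated group of line bundles on which the generic stabilizer acts trivially, with a word norm $\|\cdot\|$. Then
\begin{equation}\label{eq:coh}
h^i(L)\leq C(1+\|L\|)^d,\quad
|h^i(L+L')-h^i(L)|\leq C\|L'\|(1+\|L\|+\|L'\|)^{d-1},
\end{equation}
as one sees by writing each generator as a difference of effective divisors. Also, a nonzero section of $L$ has multiplicity at most $C\|L\|$ at every geometric point.

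\subsection{Heights over an ultraproduct}\label{sec:ultra}

Let $s_\nu\to\infty$ be positive integers. Fix a non-principal ultrafilter on $\mathbb N$; the words ``almost all'' and ``limit'' refer to it. Let $\KK$ be the field of sequences $(f_\nu)$ in $K$ with $\deg f_\nu=O(s_\nu)$, modulo equality for almost all $\nu$. It is stable under $\delta$. The factors of a polynomial of bounded degree and height $O(s_\nu)$ have height $O(s_\nu)$. So a variety $Y$ over $\KK$ is represented by varieties $Y_\nu$ over $K$.

A \emph{class} on $Y$ is a nonnegative rational combination of a symbol $F$ and of finitely many rational maps from $Y$ to projective spaces. Given finitely many maps which together are birational onto their image, let $\mathcal Y_\nu$ be the closure of the image of $Y_\nu$ in $\PP^1\times\prod\PP^{n_i}$. Each map defines the line bundle $\mathcal O(1)$ on $\mathcal Y_\nu$, and $F$ stands for $s_\nu$ fibers over $\PP^1$. Thus classes are nef.

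If $e=\dim Y$, the intersection number of $e+1$ classes on $\mathcal Y_\nu$ is $O(s_\nu)$. We define their \emph{product} as the limit of this number divided by $s_\nu$. Then $F^2=0$, and $N_1\cdots N_eF$ is the intersection number on the generic fiber. We write $N\preceq N'$ if $N'-N$ is $\mathbb Q$-linearly equivalent to an effective divisor on a birational model of $Y$ over $\KK$.

We need a uniform version of Siu's inequality.

\begin{lemma}\label{lem:siu}
Let $G$ be a class whose maps are together birational onto their image. Let $N$ be a multiple of $F$, or a multiple of one of these maps with positive-dimensional image. If $G^{e+1}>(e+1)G^eN$, then for some $m>0$ the bundle $m(G-N)$ has a nonzero section on almost every $\mathcal Y_\nu$. These sections come from one form over $\KK$.
\end{lemma}

\begin{proof}
Use the model defined by $G$. The flat families $\mathcal Y_\nu$ give maps of degree $O(s_\nu)$ from $\PP^1$ to a fixed Hilbert scheme. Let $m$ be large and divisible. Up to the twist by $F$, the direct image of $mG$ is the pullback of a bundle on this scheme generated by monomials. By \cite{KM76}, its degree is a polynomial in $m$ with coefficients $O(s_\nu)$. Hence
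\[
\lim_\nu h^0(\mathcal Y_\nu,mG)/s_\nu=G^{e+1}m^{e+1}/(e+1)!+O(m^e).
\]
Write $N=rN_0$, where $N_0$ is a general hyperplane section or a union of $s_\nu$ fibers. In the first case $N_0$ is flat over $\PP^1$ and the same argument applies to it. In both cases $\lim h^0(N_0,mG)/s_\nu=G^eN_0\,m^e/e!+O(m^{e-1})$. Now
\[
h^0(m(G-N))\geq h^0(mG)-mr\,h^0(N_0,mG)>0 .
\]
By Cramer's rule, a section of $mG$ has coordinates of height $O(s_\nu)$ in a basis of monomials.
\end{proof}

\subsection{A lemma on surfaces}

Bogomolov's theorem \cite[Corollary 6.9]{EV92} says that, for a simple normal crossing divisor $\Xi$ on a smooth projective surface, $\Omega^1(\log\Xi)$ contains no big line bundle.

\begin{lemma}\label{lem:bog}
Let $\Sigma$ be a projective surface fibered over a smooth curve $B$, and let $\cM$ be a line bundle on $\Sigma$. Let $\theta$ be a nonzero rational section of $\Omega^1\otimes\cM^{-1}$ with at most logarithmic poles on some resolution. Let $\Gamma_1,\dots,\Gamma_r$ be distinct sections through smooth points of the generic fiber. For each $i$, let $\Sigma_i\to\Sigma$ be a projective modification of finitely many fibers, such that $\Sigma_i$ is smooth over $B$ along $\Gamma_i$. Suppose that near $\Gamma_i\subset\Sigma_i$ the form $\theta$ has at most logarithmic poles along fibers and no other poles, and that it restricts to zero on $\Gamma_i$.

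Then, for $0<\tau\leq1$, the numbers
\[
\cM^2+2\tau\sum_i\cM\cdot\Gamma_i+\tau^2\sum_i(\Gamma_i^2)_{\Sigma_i}
\qquad\text{and}\qquad \cM\cdot(\text{fiber})+\tau r
\]
are not both positive.
\end{lemma}

\begin{proof}
Take a resolution dominating all $\Sigma_i$, and a sufficiently large simple normal crossing divisor $\Xi$ on it. Let $D_i$ be the pullback of $\Gamma_i$ from $\Sigma_i$. If $y$ is a local equation of $\Gamma_i$, then $\theta/y$ is logarithmic. So $\theta$ embeds $\cM+D'$ in $\Omega^1(\log\Xi)$, where $D'$ is the coefficientwise maximum of the $D_i$.

For any two divisors we have
\[
\max(D_1,D_2)^2+\min(D_1,D_2)^2\geq D_1^2+D_2^2,
\]
since the difference is twice the product of two effective divisors with no common component. In our situation the minimum is vertical, so its square is nonpositive. By induction $D'^2\geq\sum D_i^2$. Moreover $\cM\cdot D'=\sum\cM\cdot\Gamma_i$. If both numbers were positive, then $\cM+\tau D'$ would be big, and so would $\cM+D'$.
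\end{proof}

\section{Proof of the main theorem}

In this section we prove Theorem~\ref{thm:main}.

\subsubsection*{Settings}

Suppose that it fails for some $g$ and $\eps$. For every $\nu$ there are then a set $S_\nu$ and morphisms $\vp_{\nu,1},\dots,\vp_{\nu,\nu}$, admissible for $S_\nu$, which define distinct points of $X(K)$. Composing with a rational function of degree $\nu$ unramified over $S_\nu$ multiplies $\#S_\nu$ and all slopes by $\nu$. So we may assume that $s_\nu:=\#S_\nu\to\infty$ and that $\infty\notin S_\nu$. We usually write $S$ and $s$.

Let $\KK$ be as in Section~\ref{sec:ultra}. For each $a$, the sequence $(\vp_{\nu,a})_\nu$ is a point $\vp_a\in X(\KK)$. The sequence $(\vp_a)_a$ is in turn a point $\vp$ of $X$ over the ultrapower of $\KK$. Let $\FF$ be the algebraic closure of the differential field generated over $\KK$ by its coordinates. Since the $\vp_a$ are distinct, $\vp$ is not algebraic over $\KK$.

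A property holds \emph{almost always} if, for almost all $a$, it holds for almost all $\nu$. Each $f\in\FF$ is represented by algebraic functions $f_{\nu,a}$ of degree at most $C$ over $K$ and height at most $Cs$, where $C$ depends only on $f$. An algebraic differential equation holds in $\FF$ if and only if it holds almost always. A lift of $\vp$ to an $\FF$-point of a chart of $\cX$ is represented by generic lifts of the $\vp_{\nu,a}$ on finite covers of $\PP^1$. A subspace of $\Omega\otimes\FF$ gives subbundles of $\vp_{\nu,a}^*\Omega$ on such covers, of degree $O(s)$.

\subsection{A system of differential equations}

\begin{proposition}\label{prop:finite}
The field $\FF$ has finite transcendence degree over $\KK$.
\end{proposition}

\subsubsection*{Jet differentials}

In \'etale coordinates with $D=\{x_1\cdots x_r=0\}$, let $y_{j,i}$ be the jet variable $\delta^j\log x_i$ if $i\leq r$, and $\delta^jx_i$ otherwise. Give it weight $j$. Let $\mathcal E$ be the vector bundle on $\cX$ of polynomials of weight at most $m$ in the $y_{j,i}$, $1\leq j\leq k$. Under a change of coordinates, $(y_{j,i})_i$ transforms as a frame of $\Omega$, up to polynomials of weight $j$ in variables of lower order.

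Let $\Lambda$ be the set of exponents $\alpha=(\alpha_{j,i})$ with $\wt\alpha\leq m$. Put $R=\#\Lambda$, $\alpha_i=\sum_j\alpha_{j,i}$ and $|\alpha|=\sum_i\alpha_i$. Fix a small $\eta>0$ with $1/\eta\in\mathbb N$. Let $M$ be the multiple of $1/\eta$ nearest to $m\log k/(nk)$. In this subsection, $o(\cdot)$ refers to letting first $m$ and then $k$ tend to infinity. Constants $C$ are independent of $\eta,k,m$.

As $m\to\infty$, the uniform distribution on $\Lambda$ becomes that on a simplex. It is given by
\begin{equation}\label{eq:exp}
\alpha_{j,i}=\frac{m\,e_{j,i}}{jT},\qquad m-\wt\alpha=\frac{m\,e_0}{T},\qquad T=e_0+\sum e_{j,i},
\end{equation}
where $e_0$ and the $e_{j,i}$ are independent exponential variables of mean one. Thus $\alpha_{j,i}$ has mean $(1+o(1))M/(j\log k)$, and
\begin{equation}\label{eq:lln}
\text{all moments of }\ |\alpha_i/M-1|\ \text{ and }\ (m-\wt\alpha)/M\ \text{ are }o(1).
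\end{equation}
Set
\[
N=M(\eta\cL-\kappa),\qquad U=H^0\big(\cX,\mathcal E\otimes(N-\eta MD)\big)\subset H^0(\cX,\mathcal E\otimes N).
\]
Choose a smooth projective birational modification $\cX'\to\cX$ on which $\Omega$ has a full flag, with quotients $Q_1,\dots,Q_n$. Use variables adapted to the flag, and order them first by $j$ and then by $i$. Order monomials lexicographically, the last variable being the most significant. This filters $\mathcal E\otimes(N-\eta MD)$ on $\cX'$, with quotients
\[
L_\alpha=\eta M(\cL-D)+\sum_i(\alpha_i-M)Q_i .
\]
The dimension of $U$ lies between $\sum(h^0(L_\alpha)-h^1(L_\alpha))$ and $\sum h^0(L_\alpha)$. By \eqref{eq:coh} and \eqref{eq:lln},
\begin{equation}\label{eq:dimU}
\dim U=(1+o(1))\,R\,(\eta M)^n(\cL-D)^n/n! .
\end{equation}

Let $b\in S$ and $u=t-b$. A \emph{type} consists of a normalized stratum of $D$ of some codimension $r$, with its $r$ branches ordered, and a vector $e\in\mathbb Z_{>0}^r$. Call $\Phi\in U\otimes\mathcal O_{\PP^1,b}$ \emph{regular} if, for every type and every chart along its stratum, the substitution
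\begin{equation}\label{eq:subst}
x_i=u^{e_i}z_i,\qquad y_{j,i}=\tilde y_{j,i}+e_i\,\delta^j\log u\qquad(i\leq r)
\end{equation}
produces no pole along $u=0$. Here $\tilde y_{j,i}=\delta^j\log z_i$; for $i>r$ we put $\tilde y_{j,i}=y_{j,i}$. Let $\cU\subset U\otimes\mathcal O_{\PP^1}$ be the sheaf of sections which are regular at all points of $S$.

\begin{lemma}\label{lem:cost}
We have $\deg\cU\geq-o(M)\,s\dim U$.
\end{lemma}

\begin{proof}
Fix $b$ and a type, and filter $U\otimes\mathcal O_{\PP^1,b}$ by the order $p$ of the pole. For $p\geq1$, the coefficient of $u^{-p}$ involves only monomials $z^c\tilde y^\alpha$ with
\[
c_i\geq\eta M\ \ (i\leq r),\qquad \langle e,c\rangle+p\leq\gamma:=m-\wt\alpha .
\]
On $u=0$, changes of coordinates preserve $\langle e,c\rangle+\wt\alpha$ and do not decrease $c$. So the leading coefficient is a section of a bundle on the stratum. This bundle is filtered by products of $N$, of the powers $c_i$ of the conormal line bundles, and of symmetric powers of $\Omega$. Pull back to a smooth projective variety, generically finite over the stratum, on which $\Omega$ has a full flag. By \eqref{eq:coh}, each monomial then accounts for at most $C(M+|\alpha|+\gamma)^{n-r}$ conditions.

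For given $\alpha$ there are at most $(\gamma/\eta M)^r\gamma^{r+1}$ triples $(e,c,p)$. Hence the colength of $\cU$ at $b$ is at most
\[
C\eta^{-n}M^{n+1}\sum_{r=1}^n\sum_{\alpha\in\Lambda}
\Big(\frac\gamma M\Big)^{2r+1}\Big(1+\frac{|\alpha|+\gamma}M\Big)^{n}.
\]
By \eqref{eq:lln} and \eqref{eq:dimU}, this is $o(M)\dim U$.
\end{proof}

\subsubsection*{Orders of vanishing}

Lift $\vp$ to an $\FF$-point of an affine \'etale chart of $\cX\setminus D$ with \'etale coordinates $x_i=y_{0,i}$. Then every $y_{j,i}$ has a value in $\FF$. Call $y_{j,i}$ \emph{free} if its value is transcendental over $\KK$ and the values of the earlier variables, and \emph{bound} otherwise.

Let $V_j\subset\Omega\otimes\FF$ consist of the forms $\sum c_i\,dx_i$ such that, in $\Omega_{\FF/\KK}$, the form $\sum c_i\,dy_{j,i}$ is a combination of differentials of variables of lower order. The Lie derivative along $\delta$ shows that $V_j\subset V_{j+1}$. So for all $j$ at least some $j_0$, the space $V_j$ is a fixed space $V$, and $y_{j,i}$ is free exactly for $i$ in a fixed set $I$. Its cardinality is $\rho=n-\dim V$. Proposition~\ref{prop:finite} asserts that $\rho=0$.

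Let $\mathcal C$ be the conormal space, at the $k$-jet of $\vp$, of its Zariski closure over $\KK$. It has a basis indexed by the bound variables. The element indexed by $y_{j,i}$ is $dy_{j,i}$ minus a combination of differentials of earlier free variables.

For $0\neq\Phi\in U\otimes\KK$, let $d(\Phi)$ be the order of $\Phi$ at this jet. The initial form of $\Phi$ lies in $\Sym^{d(\Phi)}\mathcal C$. Let $\beta=\beta(\Phi)$ be its lexicographically leading exponent in our basis. The corresponding coefficient is $\partial^\beta\Phi(\vp)/\beta!\in\FF$. The exponents $\beta$ define a filtration of $U\otimes\KK$, and this coefficient embeds each graded piece in $\FF$. Put
\[
\beta_i=\sum_{j>j_0}\beta_{j,i}\ \ (i\notin I),\qquad
\operatorname{err}(\beta)=\sum_{i\notin I}|\beta_i-M|+\sum_{j\leq j_0}\sum_i\beta_{j,i}.
\]

\begin{lemma}\label{lem:order}
Over a basis of $U\otimes\KK$ adapted to this filtration, the mean of $\operatorname{err}(\beta)$ is at most $(C\eta+o(1))M$.
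\end{lemma}

\begin{proof}
We have $\operatorname{err}(\beta)=d-(n-\rho)M+2\sum_{i\notin I}\max(M-\beta_i,0)$. So two claims suffice.

\medskip\noindent\textbf{Claim 1.} We always have $d\leq Cm$, and the mean of $d$ is at most $(n-\rho+C\eta+o(1))M$.

Lift $\vp$ to a point of a chart of $\cX'$ which is algebraic over $\vp$, and use the variables adapted to the flag. Pulling back does not decrease orders. For each $j>j_0$, exactly $\rho$ of the new variables of order $j$ are free.

Let $\Phi$ have leading term $f\,y^\alpha$, where $f$ is a section of $L_\alpha$. Some derivative of $f$ of order at most $C(\eta M+\sum|\alpha_i-M|)$ is nonzero at our point. Apply it to $\Phi$ and evaluate the coefficients. This gives a polynomial in $y$ with leading monomial $y^\alpha$.

Such a polynomial has a derivative $\partial^{\alpha'}$ which is nonzero at the jet, where $\alpha'\leq\alpha$ involves only bound variables. Indeed, by induction we may differentiate in the earlier variables so that the top coefficient in the last variable becomes nonzero at the jet. If the last variable is free, the resulting polynomial in one variable cannot vanish at its value. If it is bound, we differentiate in it.

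Therefore
\[
d(\Phi)\leq C\Big(\eta M+\sum_i|\alpha_i-M|\Big)+\sum_{y_{j,i}\text{ bound}}\alpha_{j,i}.
\]
Choose a basis adapted both to $d$ and to the filtration by $\alpha$. At most $h^0(L_\alpha)$ of its elements have a given $\alpha$. The claim now follows from \eqref{eq:coh} and \eqref{eq:exp}--\eqref{eq:dimU}.

\medskip\noindent\textbf{Claim 2.} For $i\notin I$, the proportion of basis elements with $\beta_i<(1-\eta)M$ is $o(1)$.

Let $\FF_0$ be the field generated over $\KK$ by the $j_0$-jet of $\vp$ in our chart, and let $w_0$ be its transcendence degree. By differentiating minimal polynomials and inverting one element, we find a finitely generated $\KK$-algebra $\mathcal A$ with fraction field $\FF_0$, containing the coordinates of this jet, such that
\[
\delta\mathcal A\subset\mathcal A+\sum_{l\in I}\mathcal A\,y_{j_0+1,l}.
\]
Give a free variable of order $j>j_0$ the new weight $j-j_0$. By induction, the value of any variable of order $j$ is a polynomial of degree at most $Cj$ in fixed generators of $\mathcal A$, and of new weight at most $j$ in these free variables.

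The coefficients of $\Phi$ are functions of degree at most $Cm$ on the chart. Indeed, each differentiation raises the order of a pole at infinity by a bounded amount. By Claim~1, $\partial^\beta\Phi(\vp)$ thus has degree at most $Cm$ in the generators of $\mathcal A$. It has new weight at most $m-\wt\beta$ in the free variables.

The elements of degree at most $Cm$ in $\mathcal A$ span a space of dimension $O(m^{w_0})$. The entries of $\beta$ with $j\leq j_0$ take $O(m^{n(j_0+1)-w_0})$ values. So the number of basis elements in question is at most $Cm^{n(j_0+1)}$ times the number of lattice points with $\beta_i<(1-\eta)M$ in a simplex of dimension $n(k-j_0)$. This simplex is defined by total weight at most $m$, where bound variables have weight $j$ and free ones have weight $j-j_0$. Comparing volumes, it has at most $k^Cm^{-nj_0}R$ lattice points.

Describe it by exponential variables as in \eqref{eq:exp}. The event $T>(1+\eta/2)nk$ has probability exponentially small in $k$. Outside it, our inequality implies $\sum_{j>j_0}e_{j,i}/j<(1-\eta/2)\log k$. For every $q>0$, Markov's inequality bounds the probability of the latter by
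\[
k^{q(1-\eta/2)}\prod_{j_0<j\leq k}(1+q/j)^{-1}=O_q(k^{-q\eta/2}).
\]
So our number is $O_q(k^{C-q\eta/2}m^nR)$. Since $m\leq CkM$, this is $o(\dim U)$ for large $q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Suppose $\rho\geq1$, and consider $\psi=\vp_{\nu,a}$. At every point where $\psi$ meets $D$, make the substitution \eqref{eq:subst}, with $e_i$ the order of $x_i\circ\psi$. This modifies $\cX\times\PP^1$ near the graph of $\psi$. The graph becomes a section of a smooth family over $\PP^1$, with conormal bundle $\psi^*\Omega$. Every local section of $\cU$ is a regular section of $N$ on the relative $k$-jet space of this family. The conormal bundle of the $k$-jet of $\psi$ is filtered with quotients $\psi^*\Omega\otimes T_{\PP^1}^{\otimes j}$, $0\leq j\leq k$.

The space $\mathcal C$ and its flag give subbundles of this conormal bundle, on a finite cover. Let $\ell_{j,i}$ be the successive quotients. The line bundle $\ell_{j,i}$ maps injectively to the corresponding quotient of the flag on $V_j$, twisted by $T_{\PP^1}^{\otimes j}$. There are only finitely many spaces $V_j$. So almost always $\deg\ell_{j,i}\leq Cs+2k$. For $j>j_0$ we have more precisely $\deg\ell_{j,i}\leq l_i+2k$, where $|l_i|\leq Cs$ and, by \eqref{eq:adm},
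\[
\sum_{i\notin I}l_i=\deg V\leq\deg\psi^*\kappa-2\eps s .
\]

The filtration by $\beta$ induces a filtration of $\cU$ by subbundles. Taking leading coefficients maps the quotient of index $\beta$ to the line bundle $\psi^*N\otimes\bigotimes\ell_{j,i}^{\beta_{j,i}}$. Its degree is at most
\begin{equation}\label{eq:slope}
\big(-2\eps M+C\eta M+C\operatorname{err}(\beta)\big)s+Ckm .
\end{equation}
Since each graded piece embeds in $\FF$, finitely many indices $a$ make these maps jointly injective for almost all $\nu$. So \eqref{eq:slope} bounds the slope of the quotient. Summing, and using Lemmas~\ref{lem:cost} and~\ref{lem:order}, we get
\[
-o(M)\,s\leq(-2\eps+C\eta+o(1))Ms+Ckm .
\]
This is false if we take $\eta$ small, and then $k$, $m$ and $\nu$ large in turn.
\end{proof}

\subsection{Large linear systems of bounded height}

\begin{lemma}\label{lem:poly}
There are $q_0,\dots,q_l\in\FF$ with the following properties.
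\begin{enumerate}
\item They are homogeneous coordinates of $\vp$ in the embedding given by $\cL$.
\item They are represented by polynomials in $t$ of degree at most $Cs$.
\item Let $\mathcal R$ be the differential $\KK$-algebra which they generate. Then each $q_i$ is integral over $\KK[\delta f/f:0\neq f\in\mathcal R]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an admissible morphism $\psi$, let $E_j\subset\psi^*E$ consist of the local sections $e$ with $\nabla_\delta^ie\in\psi^*E$ generically for all $i\leq j$. These are subbundles, which decrease strictly until they become flat.

A flat subbundle of $\psi^*E$ has unitary monodromy, because the flat Hermitian form is definite on $E$. The local monodromies are unipotent and generate the monodromy group, so they act trivially on it. If the subbundle were nonzero, the abelian variety would have a constant part. This contradicts $\mu_{\min}>0$. Thus $E_g=0$.

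The map $\nabla^{j+1}$ embeds $E_j/E_{j+1}$ in $\psi^*E^\vee\otimes K_{\PP^1}(S)^{\otimes(j+1)}$. The product of the top exterior powers of these maps is a nonzero section
\[
c\in H^0\Big(\PP^1,\psi^*\big(\lambda^{-1}\otimes(E^\vee)^{\otimes g}\big)\otimes K_{\PP^1}(S)^{\otimes p}\Big),\qquad p\leq g^2 .
\]
The same construction applies to $\vp$ over $\FF$. Let $\mathcal Z$ be the Zariski closure over $\C$ of the point $[c]$ in the stack of lines of $(E^\vee)^{\otimes g}$. On $\mathcal Z$ the bundle $\mathcal O(1)$ is nef and relatively ample. The bundle $\lambda$ is nef and big on the image of $\mathcal Z$ in $\cX$. So $\mathcal O(1)+\lambda$ is big on $\mathcal Z$.

Choose a nonzero section $\sigma$ of $e(\mathcal O(1)+\lambda)-\cL$ on $\mathcal Z$ for some $e$, and a basis $X_0,\dots,X_l$ of $H^0(X,\cL)$. Let $\Delta=\prod_{b\in S}(t-b)$. Evaluating $\sigma X_i$ on $c$ gives almost always a section $q_i\,(dt/\Delta)^{pe}$ of $K_{\PP^1}(S)^{\otimes pe}$. These $q_i$ satisfy (1) and (2).

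For (3), consider a valuation ring $\mathcal O$ of $\FF$ containing the ring in question. It contains the logarithmic derivatives of all nonzero elements of the fraction field of $\mathcal R$. In residue characteristic zero this property, called monotonicity, passes to algebraic extensions \cite[Chapter 6]{ADH17}. So it holds for $\FF$.

The point $\vp$ extends to $\Spec\mathcal O\to\cX$. Since $\Omega$ is locally generated by forms $df/f$, the operator $\nabla_\delta$ preserves $\mathcal H\otimes\mathcal O$. Computing in a basis of $E\otimes\mathcal O$ adapted to the $E_j$, we see that $c$ is integral. Hence $q_i\in\mathcal O$.
\end{proof}

By Proposition~\ref{prop:finite}, the fraction field of $\mathcal R$ is generated by a finite tuple $x=(\delta^jq_i)_{i\leq l,\,j\leq j_1}$. Let $W=\Spec\KK[x]$ and $w=\dim W\geq1$. For almost all $a$, the values of $x$ define a point of $W(\KK)$, again denoted by $\vp_a$. Any nonempty open subset contains almost all of these points. In particular $W$ is geometrically integral. For a class $N$ on $W$, set
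\[
h(N)=\lim_a\lim_\nu\ (\deg\vp_{\nu,a}^*N)/s_\nu .
\]
For $j\geq j_1$, let $G_j$ be the map with homogeneous coordinates $1$ and $\delta^{j'}q_i$, $j'\leq j$. Put $H=G_{j_1}$. Since $H$ is big, every class on $W$, or on a generically finite cover of $W$, is $\preceq CH$ for some $C$.

\begin{proposition}\label{prop:large}
The numbers $h(G_j)$ are bounded. For every integer $r\geq1$ we have $rH\preceq G_j$ for all large $j$.
\end{proposition}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:poly}(2). The integral equations in Lemma~\ref{lem:poly}(3) involve finitely many $f$. Let $0\neq f_0\in\KK[x]$ be a common multiple of them in $\mathcal R$.

Let $|\cdot|$ be a multiplicative non-archimedean seminorm on $\mathcal R$, trivial on $\KK$. Write $|x|=\max(1,|x_i|)$. We claim that
\begin{equation}\label{eq:schwarz}
|f_0|\neq0\ \text{ and }\ \sup_{i,j}|\delta^jq_i|<\infty\quad\Longrightarrow\quad|x|=1 .
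\end{equation}
Indeed, $\|f\|=\sup_j|\delta^jf|$ is finite on $\mathcal R$. It is multiplicative, being the Gauss norm of the Taylor series of $f$. It extends to $\mathcal R[1/f_0]$ and satisfies $\|\delta f\|\leq\|f\|$. The integral equations give $\|q_i\|\leq1$, which proves \eqref{eq:schwarz}.

Write $|G_j|$ for the largest norm of a coordinate of $G_j$. Suppose that for infinitely many $j$ there is a divisorial absolute value of $\KK(W)$ with
\[
|x|=2,\qquad|f_0|\geq2^{-r},\qquad|G_j|\leq2^r .
\]
A limit of these is a seminorm on $\mathcal R$ which contradicts \eqref{eq:schwarz}. So for large $j$, every divisorial absolute value satisfies $|x|=1$, or $|f_0|\leq|x|^{-r}$, or $|G_j|\geq|x|^r$. In each case
\[
|f_0|\,|x|^{r-\deg f_0}\leq|G_j| .
\]
This means that $(r-\deg f_0)H\preceq G_j$, and $r$ is arbitrary.
\end{proof}

\subsection{A one-form of positive degree}

\begin{lemma}\label{lem:equi}
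Let $N$ be a rational map from $W$ to a projective space, and let $\eta>0$. For large $j$, the class $G=G_j+N$ satisfies $NG^w\geq(h(N)-\eta)\,G^wF$.
\end{lemma}

\begin{proof}
This is clear if $N$ is constant. Otherwise fix an integer $r$ with $r\eta/3>h(G)$ for all $j$. Suppose that $b=NG^w/G^wF$ is less than $h(N)-\eta$. Choose a rational $c$ between $r(b+\eta/3)$ and $r(b+2\eta/3)$. By Proposition~\ref{prop:large}, $NG^{w-1}F=o(G^wF)$ as $j\to\infty$. Hence
\[
(G+cF)^{w+1}-(w+1)(G+cF)^w\,rN\geq(w+1)(c-rb-o(1))\,G^wF>0 .
\]
Lemma~\ref{lem:siu} gives a section of a multiple of $G+cF-rN$. It is nonzero at almost all $\vp_a$, so $h(G)+c\geq r\,h(N)$. This contradicts the choice of $r$.
\end{proof}

Let $Z\subset W\times\PP^{n'}$ be a closed subvariety dominating $W$, whose generic fiber has dimension $d$ and degree $p$. Let $\xi$ be the class of the second projection. For almost all $a$, the fiber $Z_a$ over $\vp_a$ has dimension $d$ and degree $p$. Define
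\[
\mu(Z)=\lim_a\frac{\xi^{d+1}\cdot Z_a}{(d+1)p}.
\]

\begin{lemma}\label{lem:cut}
If $d\geq1$ and $\eta>0$, there is a subvariety $Z'\subset Z$ of codimension one, dominating $W$, with $\mu(Z')\leq\mu(Z)+2\eta$.
\end{lemma}

\begin{proof}
Put $\mu=\mu(Z)$. Let $N$ be the map sending a point of $W$ to the Chow form of its fiber. For a family of $d$-cycles over a curve, $\xi^{d+1}$ is the degree of the Chow map. Applied to the $\vp_a$, this gives $h(N)=(d+1)p\mu$. Applied to a general complete intersection curve of $G=G_j+N$, it gives $\xi^{d+1}G^w=NG^w$.

Fix an integer $r$ with $r\eta\geq h(G)$ for all $j$, and put $e=w+d$. Then
\[
(G+r\xi)^{e+1}\geq\binom{e+1}{d+1}r^{d+1}NG^w,\qquad
(G+r\xi)^eF=\Big(\binom ed r^dp+o(1)\Big)G^wF
\]
as $j\to\infty$, where the products on the right are taken on $W$. For the second formula, cut $Z$ by $d$ general hyperplanes. The result is generically finite over $W$, so $\xi\preceq o(1)G$ on it. Thus $\xi^{d+i}G^{w-i}F=o(G^wF)$ for $i\geq1$.

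By Lemmas~\ref{lem:equi} and~\ref{lem:siu}, for large $j$ there are $m>0$, a rational $c\geq r(\mu-\eta)$, and a nonzero section of $m(G+r\xi-cF)$. For almost all $a$ it vanishes on no component of $Z_a$. Its divisor on $Z_a$ has degree $mrp$, and the product of this divisor with $\xi^d$ has limit at most $mp\big(r(d+1)\mu+h(G)-c\big)$. So some component $Z'$ of the divisor on $Z$ dominates $W$ and has
\[
\mu(Z')\leq\frac{(d+1)\mu+(h(G)-c)/r}{d}\leq\mu+2\eta . \qedhere
\]
\end{proof}

Choose a finite surjection $X_1\to\cX$ from a projective variety, and lift $\vp$ to $X_1(\FF)$. The map $\Omega\otimes\FF\to\Omega_{\FF/\KK}$ is nonzero, because $\vp$ is not algebraic over $\KK$. Its kernel is an $\FF$-point of a Grassmann bundle over $X_1$, with tautological subbundle $\mathcal K\subset\Omega$. Let $\mathbf T$ be the bundle of lines in $\Omega/\mathcal K$, and let $L\subset\Omega/\mathcal K$ be the tautological line bundle on $\mathbf T$.

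\begin{proposition}\label{prop:line}
There is a subvariety $Z\subset W\times\mathbf T$, dominating $W$ and generically finite over it, with the following properties. At its generic point, $\mathcal K$ is the kernel of $\Omega\to\Omega_{\KK(Z)/\KK}$. For almost all $a$, there is a closed point $z_a\in Z$ over $\vp_a$, lifting $\vp_a$ to $\mathbf T$, on which $L$ has degree at least $\eps s$ for almost all $\nu$.
\end{proposition}

\begin{proof}
Let $W'$ be the closure of our $\FF$-point in the product of $W$ and the Grassmann bundle. It is generically finite over $W$. Let $Z_0\subset W\times\mathbf T$ be its preimage. Choose $H_0$ on the Grassmann bundle such that $\xi=H_0-L$ is very ample on $\mathbf T$. Let $h_0$ be the limit of the mean degree of $H_0$ on the fibers $W'_a$, divided by $s$.

On the bundle of lines of a vector bundle $Q$ over a curve, the top self-intersection of $-L$ is $-\deg Q$. So \eqref{eq:adm} gives $\mu(Z_0)\leq h_0-2\eps$. Repeated use of Lemma~\ref{lem:cut} gives $Z\subset Z_0$, generically finite over $W$, with $\mu(Z)\leq h_0-3\eps/2$. Since $Z$ dominates $W'$, the bundle $H_0$ has the same mean degree on $Z_a$ as on $W'_a$. So the mean degree of $L$ on $Z_a$ is almost always at least $5\eps s/4$.
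\end{proof}

The derivation $\delta$ extends to $\KK(Z)$. It is represented by rational vector fields on the models of $Z$ over $\PP^1$. Almost always, they are tangent to the curves defined by the $z_a$. Indeed, this holds for the $\vp_a$ on $W$, and $Z\to W$ is \'etale at $z_a$.

Contraction with $\delta$, multiplied by $dt$, is a rational section of $\Omega^\vee\otimes K_{\PP^1}(S)$. Let $P$ be its polar divisor, on a model where the map to $\PP(\mathcal O\oplus\Omega^\vee\otimes K_{\PP^1}(S))$ is regular. It does not meet the curves $z_a$, since $\vp_{\nu,a}^{-1}(D)\subset S$. For a local section $\ell$ of $\Omega$ put
\[
\theta(\ell)=\ell-\ell(\delta)\,dt .
\]
This vanishes for $\ell\in\mathcal K$. So $\theta$ maps $L-P$ to one-forms with logarithmic poles over $D$ and $S$. Almost always, $\theta$ restricts to zero on the curve $z_a$, while its restriction to the generic fiber is nonzero at $z_a$.

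The bundle $K_{\PP^1}(S)$ is the pullback of $\mathcal O(1)$ under $t\mapsto t^{s-2}$. So $L$ and $P$ are pulled back from one projective variety over $\C$, by a map defined over $\KK$. We may therefore write
\[
\cM:=L-P=H_1-H_2,
\]
where $H_1$ and $H_2$ come from very ample bundles on that variety. Put $H'=H+H_1+H_2$. It embeds a dense open subset of $Z$.

\subsection{Interpolation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We shall choose $j$ large, then $m$ large, then finitely many indices $a$, and finally $\nu$. The constants $C,C_1,C_2,C_3$ below are independent of these choices.

Put $G=G_j+H'$ on $Z$, and $d=G^wF$. By Proposition~\ref{prop:large}, there is an integer $C_1$ such that $G$ has degree at most $C_1s$ on $z_a$ almost always. Let $p$ be the degree of $Z$ over $W$. Put $C_2=2pC_1$ and $G'=G+C_2F$.

We first show that
\begin{equation}\label{eq:loss}
H'(H'+F)\,G'^{\,w-1}\leq\eta_jd,\qquad\text{where }0<\eta_j\to0 .
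\end{equation}
By Proposition~\ref{prop:large}, $H'FG'^{\,w-1}=o(d)$. Apply Lemma~\ref{lem:siu} to $G'$ and a multiple of $F$, and evaluate at the $z_a$. This gives $G'^{\,w+1}\leq(w+1)(C_1+C_2)d$. Hence $H'G'^{\,w}\leq Cd$. Since $F^2=0$, the Hodge index theorem gives
\[
(H'^2G'^{\,w-1})\,d\leq2\,(H'G'^{\,w})\,(H'FG'^{\,w-1}),
\]
and \eqref{eq:loss} follows.

\medskip\noindent\textbf{The surface.}
Since $G\preceq CG_j$, the forms of degree $m$ in the coordinates of $G_j$ span a space of dimension $r\geq dm^w/C$ on $W$, for large $m$. Choose $r$ indices $a$, having all the properties above, such that the $\vp_a$ impose independent conditions on this space. For each of them, take a form vanishing at all the chosen points but that one. Multiply its square by the forms of degree $2m$ in $H'$. As $m\geq p$, we see that the forms of degree $2m$ in $G$ restrict onto the product of the first-order neighborhoods of the $z_a$.

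Now fix $\nu$ such that all these statements hold over $K$, and such that \eqref{eq:loss} holds on the model $\mathcal Z_\nu$ with right side $2\eta_jds$.

Consider the trivial bundle on $\PP^1$ of all forms of degree $2m$ in $G$. Let $\cV$ be the subbundle of forms vanishing on the chosen $z_a$. The quotient is globally generated. It embeds in the direct image of $2mG$ from the normalizations of these curves. So its degree, which is $h^0$ of its twist by $\mathcal O(-1)$, is at most $2mC_1spr=C_2msr$.

All summands of $\cV$ have nonpositive degree. Hence at most $r/2$ of them have degree less than $-2C_2ms$. Let $\cV^+$ be the sum of the others. Its generic fiber is spanned by sections of $2mG'$. The generic fiber of $\cV$ maps onto the sum of the cotangent spaces at the $z_a$. So that of $\cV^+$ maps onto the cotangent space at $z_a$ for at least $r/2$ indices. Call these points good.

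Take $w-1$ general sections of $2mG'$ lying in $\cV^+$. At each good point, their differentials and $\theta$ form a basis of the cotangent space. Let $\Sigma_0$ be the union of the components of their zero locus through the good points. It is a surface, and $\theta$ is nonzero on each component. Intersect the hypersurfaces one at a time, discarding the components which contain no good point. Since all classes are nef, we get
\[
H'(H'+F)\cdot\Sigma_0\leq C\eta_jdm^{w-1}s\leq C\eta_j\,rs/m .
\]
Pass to a finite cover $B\to\PP^1$ over which the good points split into sections and the components have geometrically irreducible generic fibers. Then some component $\Sigma$ contains $r'\geq1$ of these sections and satisfies
\begin{equation}\label{eq:component}
H'(H'+F)\cdot\Sigma\leq C\eta_j\,r's/m .
\end{equation}

\medskip\noindent\textbf{Self-intersections.}
Let $\Gamma$ be one of these sections. In this paragraph, the degree of a coherent sheaf on $\Gamma$ includes the length of its torsion. Near $z_a$, the generic fiber of $\mathcal Z_\nu$ is cut out in its product of projective spaces by equations over $\KK$ with independent differentials. So the relative differentials of $\mathcal Z_\nu$ have degree $O_j(s)$ on $\Gamma$. Adding our $w-1$ equations gives
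\[
\deg\big(\Omega_{\Sigma/B}|_\Gamma\big)\leq O_j(s)+2m(w-1)(C_1+C_2)s .
\]

Blow up a point of $\Gamma$ where $\Sigma\to B$ is not smooth. This raises the degree of the torsion-free quotient by that of one point. It lowers the length of the torsion by at least as much, by N\'eron's smoothening lemma \cite[\S3.3, Proposition 5]{BLR90}. Repeating, we reach a model which is smooth over $B$ along $\Gamma$, and on which $-\Gamma^2$ obeys the same bound.

Further blow-ups on $\Gamma$ make the preimage of $D$ vertical near $\Gamma$. They lower $\Gamma^2$ by at most $D\cdot\Gamma\leq Cs$. For $m$ large in terms of $j$, we thus obtain a model as in Lemma~\ref{lem:bog} on which
\[
\Gamma^2\geq-C_3ms .
\]

\medskip\noindent\textbf{The contradiction.}
We have $\cM\cdot\Gamma\geq\eps s$ for each of the $r'$ sections. On $\Sigma$ we also have $\cM^2\geq-2H_1H_2\geq-H'^2$ and $\cM F\geq-H'F$. Take $\tau=\eps/(C_3m)$. By \eqref{eq:component}, the first number in Lemma~\ref{lem:bog}, normalized by the degree of $B$, and the second number are at least
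\[
\frac{r's}{m}\Big(\frac{\eps^2}{C_3}-C\eta_j\Big)\qquad\text{and}\qquad
\frac{r'}{m}\Big(\frac{\eps}{C_3}-C\eta_j\Big).
\]
Both are positive for large $j$. This contradicts Lemma~\ref{lem:bog}.
\end{proof}

\section{Applications to the Shafarevich problem}

We now check the slope condition of Theorem~\ref{thm:main} for simple abelian varieties. In characteristic zero, an isogeny of semistable abelian varieties induces an isomorphism of Hodge bundles. By Zarhin's trick, $A^\sharp=(A\times A^\vee)^4$ has a principal polarization. It is isogenous to $A^8$, so $S(A^\sharp)=S(A)$ and $\mu_{\min}(A^\sharp)=\mu_{\min}(A)$.

\begin{proof}[Proof of Theorem~\ref{thm:ample}]
Put $g'=8g$, $p=32g'$, $s=\#S(A)$ and $\mu=\mu_{\min}(A)$. An abelian scheme over $\PP^1$ is constant, so $s>0$. Choose a line subbundle of $\omega_A^\vee$ of degree $-\mu$. Eight copies of it form a subbundle $\mathcal W\subset\omega_{A^\sharp}^\vee$.

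Since $A$ is geometrically simple, a homomorphism from $A$ whose differential is not injective is zero. So $\mathcal W$ lies in the Lie algebra of no proper abelian subvariety of $A^\sharp_{\overline K}$. After a finite base change, let $\Theta$ be a symmetric line bundle defining the principal polarization. By Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Phi86}, a nonzero section of $\Theta^{p}$ vanishes at the origin along $\mathcal W$ to order at most some $J=J(g)$.

After a further base change, there is an open subgroup $\mathcal G$ of the N\'eron model which contains the $p$-torsion, and to which $\Theta^p$ extends as a cubical line bundle. By Moret-Bailly's key formula \cite[VIII.3.2]{MB85}, its direct image $\cV'$ has slope $-\frac12\deg\omega_{A^\sharp}$. By the Arakelov inequality this is at least $-g's/4$.

For $b\in S(A)$, let $X_b\neq0$ be the character group of the toric part of $A^\sharp$ at $b$. The monodromy pairing gives a positive definite integer-valued quadratic form $Q_b$ on $X_b$. For $x\in p^{-1}X_b/X_b$, let $|x|^2$ be the minimum of $Q_b$ on the coset $x$. Near a point over $b$, the $p$-torsion of the torus splits $\cV'$ into summands of equal rank, indexed by these $x$. The same group indexes the components of $\mathcal G$ met by the $p$-torsion. By the Fourier expansion of theta functions \cite[Chapters II--III]{FC90}, a section in the summand $x$ has order
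\[
\text{constant}+\tfrac p2\,|x+u|^2
\]
along the component $u$, for the valuation normalized on $K$. This order is nonnegative for $u=-x$. So the section vanishes along the identity component to order at least $\frac p2|x|^2$.

Dividing by these orders, we obtain a bundle $\cV\supset\cV'$ of sections which are regular on the identity component. A point $u$ of order two has $|u|\geq1/2$. So one of $x$ and $x+u$ has norm at least $1/4$, and the mean of $|x|^2$ is at least $1/32$. Hence the slope of $\cV$ is at least
\[
\frac{ps}{64}-\frac{g's}{4}\geq s .
\]

Filter $\cV$ by the order of vanishing along $\mathcal W$ at the zero section, where $\Theta^p$ is trivial. The quotients embed in $\Sym^j\mathcal W^\vee$ with $j\leq J$, which is semistable of slope $j\mu$. So $j\mu\geq s$ for some $j\leq J$, and $\mu\geq s/J$.
\end{proof}

\begin{corollary}\label{cor:simple}
Let $g\geq1$ and $\eps>0$. For a nonempty finite set $S\subset\PP^1$, consider the simple semistable abelian varieties $A/K$ of dimension $g$ with $S(A)\subset S$ and $\#S(A)\geq\eps\,\#S$. The number of their isogeny classes is bounded in terms of $g$ and $\eps$. So is the number of isomorphism classes of such $A$ with a principal polarization.
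\end{corollary}

\begin{proof}
By Theorem~\ref{thm:ample}, $\mu_{\min}(A)\geq c(g)\eps\,\#S$. For the second assertion, apply Theorem~\ref{thm:main} to $A$. For the first, apply it to $A^\sharp$, which determines $A$ up to isogeny.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
We use induction on $g$. Let $S$ be the support of $\mathfrak f$, and let $A$ be as in the theorem. Then $S\neq\varnothing$. The simple factors of $A$ are semistable, and their conductors add up to $\mathfrak f$. So one factor $A_1$ has $\#S(A_1)\geq\#S/g$. By Corollary~\ref{cor:simple}, the number of possible isogeny classes of $A_1$ is bounded in terms of $g$.

Write $A$ as $A_1\times A_2$ up to isogeny. Then $A_2$ is semistable and has no constant part. Its dimension is less than $g$, and its conductor is determined by $\mathfrak f$ and the class of $A_1$. The induction hypothesis bounds the number of classes of $A_2$.
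\end{proof}

\begin{thebibliography}{BCPZZ26}\small

\bibitem[ADH17]{ADH17} M. Aschenbrenner, L. van den Dries, J. van der Hoeven, \emph{Asymptotic differential algebra and model theory of transseries}, Ann. of Math. Stud. 195, 2017.

\bibitem[BCPZZ26]{BCPZZ26} J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, K. Z. Zheng, \emph{Algorithmic list decoding of Reed--Solomon codes up to capacity}, arXiv:2609.08005.

\bibitem[BLR90]{BLR90} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[Bos96]{Bos96} J.-B. Bost, \emph{P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres}, Ast\'erisque 237 (1996).

\bibitem[Cad26]{Cad26} B. Cadorel, \emph{Generalized algebraic Morse inequalities and Hasse--Schmidt jet differentials}, arXiv:2604.19207.

\bibitem[Cap00]{Cap00} L. Caporaso, \emph{Remarks about uniform boundedness of rational points over function fields}, arXiv:math/0004078.

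\bibitem[Cap02]{Cap02} L. Caporaso, \emph{On certain uniformity properties of curves over function fields}, Compositio Math. 130 (2002).

\bibitem[CT12]{CT12} A. Cadoret, A. Tamagawa, \emph{Uniform boundedness of $p$-primary torsion of abelian schemes}, Invent. Math. 188 (2012).

\bibitem[CT13]{CT13} A. Cadoret, A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. 162 (2013).

\bibitem[Del87]{Del87} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Progr. Math. 67, 1987.

\bibitem[EV92]{EV92} H. Esnault, E. Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem[Fal83]{Fal83} G. Faltings, \emph{Arakelov's theorem for abelian varieties}, Invent. Math. 73 (1983).

\bibitem[FC90]{FC90} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

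\bibitem[GG80]{GG80} M. Green, P. Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, in The Chern Symposium 1979, Springer, 1980.

\bibitem[GG26]{GG26} Z. Gao, K. Gu, \emph{Uniformity in rational torsion and small points on abelian varieties}, arXiv:2608.22285.

\bibitem[Hei04]{Hei04} G. Heier, \emph{Uniformly effective Shafarevich conjecture on families of hyperbolic curves over a curve with prescribed degeneracy locus}, J. Math. Pures Appl. 83 (2004).

\bibitem[HS88]{HS88} M. Hindry, J. Silverman, \emph{The canonical height and integral points on elliptic curves}, Invent. Math. 93 (1988).

\bibitem[JSX26]{JSX26} Z. Ji, J. Song, J. Xie, \emph{A geometric approach to the uniform boundedness of $\ell$-primary torsion points}, arXiv:2601.15089.

\bibitem[KM76]{KM76} F. Knudsen, D. Mumford, \emph{The projectivity of the moduli space of stable curves I}, Math. Scand. 39 (1976).

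\bibitem[LM95]{LM95} S. Lu, Y. Miyaoka, \emph{Bounding curves in algebraic surfaces by genus and Chern numbers}, Math. Res. Lett. 2 (1995).

\bibitem[LY26]{LY26} N. Looper, J. W. Yap, \emph{Uniform boundedness of small points on abelian varieties over function fields}, arXiv:2603.23396.

\bibitem[MB85]{MB85} L. Moret-Bailly, \emph{Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque 129 (1985).

\bibitem[Phi86]{Phi86} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986).

\bibitem[RT96]{RT96} D. Roy, J. Thunder, \emph{An absolute Siegel's lemma}, J. Reine Angew. Math. 476 (1996).

\bibitem[Yua08]{Yua08} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).

\bibitem[Zha95]{Zha95} S.-W. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995).

\end{thebibliography}
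\end{document}
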